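\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{notation}{Notation}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Sel}{Sel}
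\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\RT}{RT}

\begin{document}

\title{Parities of finite Selmer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
T.~and V.~Dokchitser showed that a Brauer relation determines the parity of a
combination of $p^\infty$-Selmer ranks from local data. We pass from Selmer
ranks to finite Selmer groups. For every principally polarised abelian variety
over a number field, we show that a sum of local terms decides whether the
non-divisible $2$-part of the Tate--Shafarevich group has square order.
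Poonen and Stoll proved this for Jacobians. It follows that the Dokchitsers'
formula extends to all isogenies of principally polarised abelian varieties,
at all primes. Granting the finiteness of Tate--Shafarevich groups, we also
obtain a local formula for the order of every $n$-Selmer group, divided by that
of the rational $n$-torsion, modulo squares.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a principally polarised abelian variety over a number field $K$,
and let $F/K$ be a Galois extension with group $G$. For a prime $p$, write
$m_\rho$ for the multiplicity of $\rho$ in the $\Q_pG$-representation
$\X_p(A/F)$ dual to the $p^\infty$-Selmer group. To a Brauer relation
$\Theta=\sum H_i-\sum H_j'$ in $G$, T.~and V.~Dokchitser attach a set
$\cS_\Theta$ of self-dual representations, and they prove
\cite[Thm.~1.6]{DD} that
\begin{equation}\label{dd}
  \sum_{\rho\in\cS_\Theta}m_\rho\equiv
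  \ord_p\frac{\prod_iC(A/F^{H_i})}{\prod_jC(A/F^{H'_j})}\pmod 2 .
\end{equation}
Here $C$ is a product of local terms. For $p=2$ they assume that the
polarisation comes from a $K$-rational divisor. The non-divisible part of the
Tate--Shafarevich group then contributes only squares, and drops out of the
calculation. Our aim is to compute this contribution in general. This extends
their method from Selmer ranks to finite Selmer groups, and from Brauer relations
to arbitrary isogenies.

Write $\Sha_0$ for $\Sha$ modulo its divisible part. By Poonen and Stoll
\cite{PS}, the group $\Sha_0(A/K)[p^\infty]$ has the form $T\times T$ for odd
$p$, and
$$
  \Sha_0(A/K)[2^\infty]\cong T\times T\times(\Z/2)^{\iota(A/K)},
  \qquad \iota(A/K)\in\{0,1\}.
$$
Both values of $\iota$ occur. For $k\ge1$ we therefore have
\begin{equation}\label{selorder}
  \frac{|\Sel_{p^k}(A/K)|}{|A(K)[p^k]|}\equiv
  p^{\,k\rk_p(A/K)}\cdot\gcd(p,2)^{\iota(A/K)}\pmod{\Q^{*2}} .
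\end{equation}
Formula \eqref{dd} and the $p$-parity conjecture both concern the first factor
on the right. Our main result concerns the second. To state it, we fix what is
meant by a local formula.

\begin{definition}\label{deflocal}
Let $Y$ be a scheme or algebraic space of finite type over $\Q$, and let $f$ be
a $\Z/2$-valued function on the points of $Y$ over all number fields. We call $f$
{\em local} if $Y$ is a finite disjoint union of locally closed subvarieties $U$
with the following property. There are a model $\cU$ of $U$, of finite type over
some $\Z[1/N]$, and a function $f_\cK:U(\cK)\to\Z/2$ for each local field $\cK$
of characteristic $0$, such that
\begin{enumerate}
\item $f_\cK$ is locally constant;
\item $f_\cK$ vanishes on $\cU(\cO_\cK)$ when $\cK$ is non-archimedean;
\item $f(s)=\sum_vf_{K_v}(s)$ for every number field $K$ and every $s\in U(K)$.
\end{enumerate}
All functions are understood to be invariant under isomorphisms of fields.
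\end{definition}

The sum in (3) runs over all places, and is finite by (2). In particular, the value
of $f$ at an $S$-integral point of $\cU$ is determined by approximations to that
point at the places in $S$ and at infinity.

\begin{theorem}[$=$ Theorem \ref{main}]\label{imain}
For every principally polarised abelian scheme $A\to Y$, the function
$s\mapsto\iota(A_s/K)$ is local.
\end{theorem}

Call a basis of invariant differentials a {\em frame}. In characteristic $0$,
framed principally polarised abelian varieties have no automorphisms, so those of
a given dimension form a single family over an algebraic space of finite type.
We fix a choice of local terms for each of these families. This defines an
invariant $\mu(A/\cK)\in\{0,1\}$ of framed principally polarised abelian varieties
over local fields, such that
$$
  \iota(A/K)\equiv\sum_v\mu(A/K_v)\pmod2
$$
for every $A/K$ and every frame over $K$. With $\Omega$ the product of the
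archimedean periods, put
$$
  \tilde C(A/K)=\Omega(A/K)\,C(A/K)\prod_v2^{\mu(A/K_v)}.
$$

Now let $\phi:A\to B$ be any isogeny of principally polarised abelian varieties
over $K$. The polarisations make $\phi^t\phi$ an endomorphism of $A$. Decompose
$\X_p(A/K)=\bigoplus\rho^{\oplus m_\rho}$ into simple
$\End(A)\otimes\Q_p$-modules, and let $\cS_\phi$ be the set of those $\rho$ for
which $\ord_p\det(\phi^t\phi\,|\,\rho)$ is odd.

\begin{theorem}[$=$ Theorem \ref{isog}]\label{iisog}
For every such $\phi$ and every prime $p$,
$$
  \sum_{\rho\in\cS_\phi}m_\rho\equiv
  \ord_p\frac{\tilde C(A/K)}{\tilde C(B/K)}\pmod2 .
$$
\end{theorem}

Formula \eqref{dd} is the case in which $A$ and $B$ are products of Weil
restrictions (Example \ref{exbrauer}). Theorems \ref{imain} and \ref{iisog} are
unconditional. The next one uses the finiteness of Tate--Shafarevich groups,
which is reported in \cite[\S1]{Geh} as a recent theorem of OpenAI. We keep it as
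an explicit hypothesis, and use it nowhere else.

\begin{theorem}[$=$ Theorem \ref{seln}]\label{iseln}
Suppose that Tate--Shafarevich groups of abelian varieties over number fields are
finite. Then there is a second local invariant $\nu$ such that, for every framed
principally polarised $A/K$ and every $n\ge1$,
$$
  \frac{|\Sel_n(A/K)|}{|A(K)[n]|}\equiv
  \prod_v n^{\nu(A/K_v)}\gcd(n,2)^{\mu(A/K_v)}\pmod{\Q^{*2}}.
$$
\end{theorem}

Unlike \eqref{dd}, this applies to each field separately. For $n=2$ there is an
unconditional formula whenever $A[2]$ has a Galois stable Lagrangian subgroup
(Example \ref{exlagr}).

\medskip

The closest earlier result is that of Poonen and Stoll \cite{PS}: for the Jacobian
of a curve, $\iota$ is the parity of the number of deficient places. For a general
principally polarised abelian variety, Morgan \cite{Mor} gave a local formula for
the {\em change} in $\iota$ under quadratic twist. The Poonen--Stoll formula is what
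allows V.~Dokchitser and Maistret \cite{DM}, and more recently Gehrunger \cite{Geh},
to treat isogenies of abelian surfaces. It also underlies the work of V.~Dokchitser,
Green, Konstantinou and Morgan \cite{DGKM}, who extend \eqref{dd} to curves with
automorphisms and, assuming $\Sha$ finite, give a local formula for the parity of
the rank of any Jacobian. Theorem \ref{imain} supplies the corresponding input
when there is no curve, and our deduction of Theorem \ref{iseln} follows the pattern
of \cite{DM,DGKM}. Other developments of \eqref{dd} and of the related formula of
Mazur and Rubin \cite{MR} compare ranks with root numbers; see
\cite{DD2,Nek,GJS}. We do not pursue that comparison here.

The proof of Theorem \ref{imain} starts from the fact that $\iota(A/K)$ is a value
of the Cassels--Tate pairing. That pairing is defined by a sum over places, but the
summands involve a global cochain $\epsilon$ which trivialises a class of degree $3$.
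Class field theory provides $\epsilon$ for one $A/K$ at a time, with no control on how
it varies. We show that the class in question vanishes over {\em every} field of
characteristic $0$ (Theorem \ref{vanish}), so that $\epsilon$ can be chosen
algebraically in families. For this we use a theorem of Abdurrahman and Venkatesh
\cite{AV} on Reidemeister torsion of $3$-manifolds. It lets us exchange the class,
which is built from $A[4]$, for a simpler one built from $A[5]$.

Deriving a local formula from a universal cochain is an idea found in \cite{Mor}
and in arithmetic Chern--Simons theory \cite{CS}. Sawin and Wood \cite{SW} showed
that, on $3$-manifolds, the analogous parity in characteristic $2$ is governed by a
class of degree $3$.

Our results fall short of the ideal in two respects. First, $\mu$ is given by the
formula \eqref{mudef}, in terms of a cochain on a finite group. We prove that this
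cochain exists but do not write it down. We do not express $\mu$ through classical
invariants, or show that it can be made independent of the frame. Secondly, for a
non-principal polarisation $\lambda$ we prove only that the analogue of $\iota$ is
determined by $\ker\lambda$, up to local terms (Corollary \ref{nonprincipal}).

\begin{notation}
Throughout, $K$ is a number field and $\cK$ a local field of characteristic $0$.
For an abelian variety $A/K$ with a non-zero invariant exterior form $\omega$ of top
degree, we follow \cite{DD} and write

\smallskip\noindent
\begin{tabular}{ll}
$A^t$, $\phi^t$ & dual abelian variety, dual isogeny\\
$\X_p(A/K)$ & $\Hom(\Sel_{p^\infty}(A/K),\Q_p/\Z_p)\otimes\Q_p$\\
$\rk_p(A/K)$ & the dimension of $\X_p(A/K)$\\
$C(A/K)$ & $\prod_{v\nmid\infty}c_v|\omega/\omega_v^o|_v$, with $c_v$ the Tamagawa number\\
 & and $\omega_v^o$ a N\'eron form\\
$\Omega(A/K)$ & the product over $v|\infty$ of the $\omega$-volumes of $A(K_v)$.
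\end{tabular}
\smallskip

\noindent
The product $\Omega(A/K)C(A/K)$ does not depend on $\omega$. Cohomology of fields,
schemes and stacks is \'etale cohomology, and we identify $\{\pm1\}$ with $\Z/2$.
\end{notation}

\section{A characteristic class}

Let $A\to Y$ be a principally polarised abelian scheme in characteristic $0$, with
Weil pairing $e$ on $A[2]$. A {\em quadratic refinement} is a function
$q:A[2]\to\Z/2$ with $q(x+y)=q(x)+q(y)+e(x,y)$. These functions form a torsor under
$\Hom(A[2],\Z/2)=A[2]$; let $c\in H^1(Y,A[2])$ be its class. With $\beta$ the
connecting map of $0\to A[2]\to A[4]\to A[2]\to0$, define
$$
  \theta(A)=\beta c\cup c\in H^3(Y,\Z/2).
$$
This section is devoted to the following theorem.

\begin{theorem}\label{vanish}
If $A$ is a principally polarised abelian variety over a field $k$ of
characteristic $0$, then $\theta(A)=0$ in $H^3(k,\Z/2)$.
\end{theorem}

We first study $\theta$ topologically. By a {\em symplectic lattice} on a space we
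mean a local system $\Lambda$ of finitely generated free $\Z$-modules with a unimodular
alternating form $\langle\,,\rangle$. Using $\Lambda/2$ and $\Lambda/4$ in place of
$A[2]$ and $A[4]$ defines $c$ and $\theta(\Lambda)$. In particular, there is a
universal class $\theta\in H^3(\Sp_{2g}(\Z),\Z/2)$.

The first lemma is the topological counterpart of the criterion of Poonen and Stoll.
Its proof adapts the classical relation between linking forms and Steenrod squares;
compare \cite{Feng,PR}.

\begin{lemma}\label{linking}
Let $\Lambda$ be a symplectic lattice on a closed oriented $3$-manifold $M$. Then
$$
  \ord_2|H^2(M,\Lambda)_\tors|\equiv\theta(\Lambda)[M]\pmod2 .
$$
\end{lemma}

\begin{proof}
Triangulate $M$, order the vertices, and form cup products using
$\langle\,,\rangle$. The group $H=H^2(M,\Lambda)_\tors$ carries the non-degenerate
linking form
$$
  \lk(x,x')=\tfrac1n(y\cup x')[M]\in\Q/\Z,
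$$
where $x,x'$ are cocycles and $dy=nx$. As $\langle\,,\rangle$ is alternating, the
Leibniz rule and Steenrod's formula for $\cup_1$ read
$$
  d(y\cup y)=n(x\cup y-y\cup x),\qquad
  d(x\cup_1y)=x\cup y+y\cup x+n\,x\cup_1x .
$$
Evaluating both on $[M]$ gives $\lk(x,x)=\frac12(x\cup_1x)[M]$.

We compute $x\cup_1x$ modulo $2$. Choose a quadratic refinement $q_i$ at each
vertex $i$. Then $c$ is represented by the cocycle with
$\langle c_{01},\cdot\rangle=q_0+q_1$. On a $3$-simplex we have
$x_{012}+x_{023}=x_{013}+x_{123}$, and so
\begin{align*}
  (x\cup_1x)_{0123}&=\langle x_{023},x_{012}\rangle+\langle x_{013},x_{123}\rangle\\
  &=q_0(x_{012})+q_0(x_{023})+q_0(x_{013})+q_0(x_{123})\\
  &=(dh)_{0123}+\langle c_{01},x_{123}\rangle ,
\end{align*}
where $h$ is the $2$-cochain $h_{012}=q_0(x_{012})$. Let $w\in H$ be the image of $c$
under the connecting map of $0\to\Lambda\to\Lambda\to\Lambda/2\to0$. Then $2w=0$, and
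$w$ reduces to $\beta c$. We have shown that
$$
  \lk(x,x)=\tfrac12(c\cup x)[M]=\lk(w,x)\quad\text{for all }x\in H,
$$
and in particular $\lk(w,w)=\frac12\theta(\Lambda)[M]$.

Thus $\lk$ is antisymmetric, and alternating on $w^\perp$. A finite abelian group with
a non-degenerate alternating form has square order. If $\lk(w,w)=0$, this applies to
$w^\perp/\langle w\rangle$, so $|H|$ is a square. Otherwise
$H=\langle w\rangle\oplus w^\perp$, and $|H|$ is twice a square.
\end{proof}

For a commutative ring $R$ in which $2$ is invertible, consider the second equivariant
\'etale Chern class of the standard representation of the discrete group $\Sp_{2g}(R)$,
with coefficients $\Z/2$. Slant product with it is a homomorphism
$$
  c_\et:H_3(\Sp_{2g}(R),\Z)\longrightarrow H^1(\Spec R,\Z/2),
$$
natural in $R$. If $R=E$ is a field, the target is $E^*/E^{*2}$.

A symplectic $E$-local system $V$ on a closed oriented $3$-manifold $M$ has a class
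$[M,V]\in H_3(\Sp_{2g}(E),\Z)$. It also has a Reidemeister torsion $\RT(M,V)$, computed
with bases of $H^i(M,V)$ and $H^{3-i}(M,V)$ that are Poincar\'e dual. Up to sign
conventions, this is a well-defined element of $E^*/E^{*2}$. We use the main
topological theorem of \cite{AV}, omitting its determination of the sign.

\begin{theorem}[Abdurrahman--Venkatesh \cite{AV}]\label{av}
If $E$ is a field of characteristic different from $2$, then
$\RT(M,V)=\pm\,c_\et([M,V])$ in $E^*/E^{*2}$.
\end{theorem}

Next we construct a class from $5$-torsion. For $\chi\in H^1(-,\Z/4)$, let $\bar\chi$
be its reduction modulo $2$, and let $b\chi\in H^2(-,\Z/2)$ be its image under the
connecting map of $0\to\Z/2\to\Z/8\to\Z/4\to0$. Let $W$ be a local system of
$\F_5$-vector spaces, and $\pi$ the finite covering that parametrises the lines in $W$.
Fix an isomorphism $\F_5^*\cong\Z/4$. The tautological line then has a class $\chi$
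in $H^1$ of the covering with coefficients $\Z/4$, and we put
$$
  \gamma(W)=\pi_*(\bar\chi\cup b\chi)\in H^3(-,\Z/2).
$$
Here $\pi_*$ is the transfer. The construction commutes with pullback, and makes sense
for spaces, groups, schemes and stacks.

\begin{lemma}\label{generator}
For $g\ge1$, the group $H^3(\Sp_{2g}(\F_5),\Z/2)$ is generated by $\gamma(\F_5^{2g})$.
\end{lemma}

\begin{proof}
For odd $q$, the mod $2$ cohomology of $\Sp_{2g}(\F_q)$ is the tensor product of a
polynomial algebra on generators of degrees $4i$ and an exterior algebra on generators
of degrees $4i-1$, for $1\le i\le g$ \cite{FP}. So our group has order $2$, and it is
enough to show that $\gamma$ restricts non-trivially to
$Q_8\subset\SL_2(\F_5)\subset\Sp_{2g}(\F_5)$.

This restriction is a sum over the $Q_8$-orbits of lines in $\F_5^2\oplus\F_5^{2g-2}$.
A line in the second summand has $\chi=0$, and a line in neither summand has trivial
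stabiliser. These contribute nothing. The six lines in $\F_5^2$ are the eigenlines of the
three subgroups $C_4\subset Q_8$. They form three orbits, and on each stabiliser $\chi$ is
an isomorphism, so $\bar\chi\cup b\chi$ generates $H^3(C_4,\Z/2)$. The transfer
$H^3(C_4,\Z/2)\to H^3(Q_8,\Z/2)$ is an isomorphism, being the transfer in top degree
for $S^3/C_4\to S^3/Q_8$. Hence the restriction is three times the non-zero class.
\end{proof}

\begin{proposition}\label{compare}
For $g\ge4$ there is an $\eta\in\Z/2$ such that $\theta=\eta\,\gamma(\F_5^{2g})$ in
$H^3(\Sp_{2g}(\Z),\Z/2)$.
\end{proposition}

\begin{proof}
Every element of $H_3(\Sp_{2g}(\Z),\Z)$ is the class $[M,\Lambda]$ of a symplectic lattice
on a closed oriented $3$-manifold. Use Poincar\'e dual $\Z$-bases of the groups
$H^i(M,\Lambda)/\tors$ to compute the Reidemeister torsion. Up to sign, it is then the
alternating product of the orders of the $H^i(M,\Lambda)_\tors$. The torsion subgroups
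of $H^1$ and $H^3$ are dual to each other, and $H^0$ is torsion-free. So Theorem \ref{av}
gives
$$
  c_\et([M,\Lambda\otimes\Q])=\pm|H^2(M,\Lambda)_\tors|\quad\text{in }\Q^*/\Q^{*2}.
$$
By Lemma \ref{linking}, its $2$-adic valuation modulo $2$ is $\theta(\Lambda)[M]$.

By naturality, this square class is $c_\et([M,\Lambda[\frac12]])$, an element of
$$
  H^1(\Spec\Z[\tfrac12],\Z/2)=\{\pm1,\pm2\}\subset\Q^*/\Q^{*2}.
$$
Modulo $5$, the numbers $\pm1$ are squares and $\pm2$ are not. Applying naturality to
$\Z[\frac12]\to\F_5$, we find that
$$
  \theta(\Lambda)[M]=c_\et([M,\Lambda/5])\quad\text{in }\F_5^*/\F_5^{*2}=\Z/2 .
$$
By Lemma \ref{generator} and the universal coefficient theorem, the homomorphism $c_\et$
for $\F_5$ is evaluation of $\eta\gamma$ for some $\eta$. So $\theta-\eta\gamma$
vanishes on $H_3(\Sp_{2g}(\Z),\Z)$. Finally, for $g\ge4$ we have
\begin{equation}\label{lowhomology}
  H_1(\Sp_{2g}(\Z),\Z)=0,\qquad H_2(\Sp_{2g}(\Z),\Z)\cong\Z
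\end{equation}
(see e.g.\ \cite{Put}). Hence $H^3(\Sp_{2g}(\Z),\Z/2)=\Hom(H_3(\Sp_{2g}(\Z),\Z),\Z/2)$,
and the claim follows.
\end{proof}

The advantage of $\gamma$ is that its vanishing over fields is elementary.

\begin{lemma}\label{gammafield}
If $k$ is a field of characteristic $0$ and $W$ is a finite-dimensional
$\F_5$-representation of $\Gal(\bar k/k)$, then $\gamma(W)=0$.
\end{lemma}

\begin{proof}
The class $\gamma(W)$ is a sum of corestrictions from finite extensions of $k$. So it
suffices to show that $\bar\chi\cup b\chi=0$ for every such field $k$ and every
$\chi\in H^1(k,\Z/4)$. Write $(a)\in H^1(k,\Z/2)$ for the Kummer class of $a\in k^*$.
Since $\bar\chi$ lifts to $\Z/4$, its Bockstein vanishes, that is,
\begin{equation}\label{chisquare}
  \bar\chi\cup(-1)=\bar\chi\cup\bar\chi=0 .
\end{equation}
Over $k(i)$, both $\Z/8$ and the module of $8$th roots of unity are extensions of $\Z/4$
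by $\Z/2$. The Galois group acts on the second through $1+4\cdot(i)$, so the two
connecting maps on $H^1$ differ by $\chi\mapsto(i)\cup\bar\chi$. The second connecting map
is zero by Kummer theory. As $2i=(1+i)^2$, we get $b\chi=\bar\chi\cup(2)$ over $k(i)$.

A Brauer class of $k$ that splits over $k(i)$ has the form $(-1)\cup(a)$. Therefore
$b\chi=\bar\chi\cup(2)+(-1)\cup(a)$ for some $a\in k^*$, and $\bar\chi\cup b\chi=0$
by \eqref{chisquare}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanish}]
An elliptic curve has a canonical quadratic refinement, the one that equals $1$ on all
three points of order $2$. So multiplying $A$ by an elliptic curve does not change
$\theta(A)$, and we may assume that $g=\dim A\ge4$.

Let $\cA$ be the moduli stack over $\Q$ of principally polarised abelian varieties of
dimension $g$, with universal family $\mathbf A$. Put
$$
  \kappa=\theta(\mathbf A)-\eta\,\gamma(\mathbf A[5])\in H^3(\cA,\Z/2).
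$$
The mod $2$ cohomology of $\cA_{\bar\Q}$ is that of $\Sp_{2g}(\Z)$. So $\kappa$ vanishes
on $\cA_{\bar\Q}$ by Proposition \ref{compare}. By \eqref{lowhomology},
$$
  H^1(\cA_{\bar\Q},\Z/2)=0,\qquad H^2(\cA_{\bar\Q},\Z/2)\cong\Z/2 .
$$
Let $\ell\in H^2(\cA,\Z/2)$ be the first Chern class of the Hodge line bundle. It generates
$H^2(\cA_{\bar\Q},\Z/2)$. Indeed, on a product of elliptic curves with one factor
$y^2=x^3-x$, the automorphism group $C_4$ of that factor acts faithfully on the Hodge
line, so $\ell$ is non-zero in $H^2(C_4,\Z/2)$.

The Hochschild--Serre spectral sequence for $\cA_{\bar\Q}\to\cA$ now shows that
$$
  \kappa=a_1\cup\ell+a_3\qquad\text{with }a_j\in H^j(\Q,\Z/2).
$$
Pull this back along the point $\Spec k\to\cA$ given by $A$. The class $\ell$ dies because
line bundles over a field are trivial, and $\gamma$ dies by Lemma \ref{gammafield}. So
$\theta(A)$ is the image of $a_3$. This applies in particular to a product of $g$ elliptic
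curves over $\Q$, for which $c=0$. Hence $a_3=0$.
\end{proof}

\section{Local formulae for Selmer groups}

We begin with some remarks on Definition \ref{deflocal}. By Noetherian induction, a function
on $Y$ is local as soon as every irreducible closed subspace has a dense open subvariety $U$ on
which it is local. So we may always work on a smooth irreducible variety $U$, and shrink it
as needed. Sums and pullbacks of local functions are local, since any two models agree after
enlarging $N$.

If $U'\to U$ is finite \'etale and $f$ is local on $U'$, then so is its {\em trace}
$s\mapsto\sum_tf(t)$ on $U$, where $t$ runs over the closed points of the fibre $U'_s$. To see
this, shrink $U$, extend the covering to a finite \'etale map of models, and add up the local
terms along the fibres.

For an isogeny $\phi:A\to B$ over $K$, let $\phi_v:A(K_v)\to B(K_v)$ be the induced map, and put
$$
  z(\phi)=\prod_v\frac{|\coker\phi_v|}{|\ker\phi_v|}
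  =\frac{\Omega(B/K)\,C(B/K)}{\Omega(A/K)\,C(A/K)} .
$$
The second equality is the usual comparison of Haar measures \cite[\S I.7]{Mil}. By the
{\em Kummer image} of $\phi$ over $\cK$ we mean the image of $B(\cK)$ in $H^1(\cK,\ker\phi)$.

\begin{lemma}\label{kummer}
Let $\phi:A\to B$ be an isogeny of abelian schemes over $U$. The Galois module $\ker\phi_s$ and
the Kummer image of $\phi_s$ are locally constant in $s\in U(\cK)$. For every prime $p$, the
function $s\mapsto\ord_pz(\phi_s)\bmod2$ is local.
\end{lemma}

\begin{proof}
The fibres of a finite \'etale covering over $\cK$-points are locally constant as Galois sets.
This identifies the kernels near a given $s$. Choose representatives in $B_s(\cK)$ for the finite
cokernel of $\phi_s$. Since $B\to U$ is smooth, they extend to continuous sections near $s$, and
their preimages under $\phi$ are locally constant torsors. So the Kummer image at a nearby point
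contains the one at $s$. The same is true for $\phi^t$. By Tate local duality the Kummer images of
$\phi$ and $\phi^t$ are exact annihilators of each other, so both are locally constant.

It follows that the factors of $z(\phi_s)$ are locally constant. They equal $1$ at finite places of
good reduction that do not divide $\deg\phi$, which gives the last claim.
\end{proof}

\begin{theorem}[$=$ Theorem \ref{imain}]\label{main}
For every principally polarised abelian scheme $A\to Y$, the function $s\mapsto\iota(A_s/K)$ is
local.
\end{theorem}

\begin{proof}
We use the following facts about a principally polarised abelian variety. The torsor of quadratic
refinements is isomorphic to the torsor of symmetric line bundles inducing the polarisation
\cite{PR}. So $c$ maps to the class in $H^1(-,A)$ that is studied in \cite{PS}. By that paper, this
class is zero over local fields. Over a number field it therefore lies in $\Sha[2]$, and its
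Cassels--Tate pairing with itself is $\iota/2\in\Q/\Z$.

Let $k$ be the function field of $U$. By Theorem \ref{vanish}, there are a finite Galois extension
$k'/k$ containing $k(A[4])$, with group $\Gamma$, and cochains
$$
  c\in Z^1(\Gamma,A[2]),\qquad\sigma\in C^1(\Gamma,A[4]),\qquad\epsilon\in C^2(\Gamma,\Z/2),
$$
such that $c$ represents the torsor of quadratic refinements and
$$
  2\sigma=c,\qquad d\epsilon=d\sigma\cup c .
$$
After shrinking $U$, choose a model $\cU$ over $\Z[1/N]$, with $N$ even, such that $A$ extends to a
principally polarised abelian scheme over $\cU$, and $k'/k$ extends to a $\Gamma$-torsor
$\cU'\to\cU$ that trivialises $A[4]$.

Let $s\in U(\cK)$. A geometric point of $\cU'$ above $s$ gives a homomorphism
$\Gal(\bar\cK/\cK)\to\Gamma$, along which we pull back $c$, $\sigma$ and $\epsilon$. The class of $c$
lies in the Kummer image for multiplication by $2$. So there is a cocycle $\xi\in Z^1(\cK,A_s[4])$
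with $2\xi=c$, whose class lies in the Kummer image for multiplication by $4$. The cochain
$\sigma-\xi$ takes values in $A_s[2]$, and $(\sigma-\xi)\cup c-\epsilon$ is a cocycle. Define
\begin{equation}\label{mudef}
  f_\cK(s)=2\inv_\cK\bigl((\sigma-\xi)\cup c-\epsilon\bigr)\in\Z/2,
\end{equation}
where $\inv_\cK:H^2(\cK,\Z/2)\to\frac12\Z/\Z$ is the local invariant.

This does not depend on the choices. Two choices of $\xi$ differ by a cocycle with values in
$A_s[2]$ which becomes trivial in $H^1(\cK,A_s)$. Its class lies in the Kummer image, so it pairs
trivially with $c$. As for the geometric point, $c$, $\sigma$ and $\epsilon$ are \v Cech cochains
for $\cU'\to\cU$. So the cocycle in \eqref{mudef} can be formed on the covering
$\cU'_s\times_\cK\Spec\cK'$ of $\Spec\cK$, for a large finite extension $\cK'/\cK$. Choosing a
geometric point only refines this covering, and does not affect the cohomology class.

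We now check the three conditions of Definition \ref{deflocal}.

(1) Near $s$, the homomorphism to $\Gamma$ can be taken to be constant. By Lemma \ref{kummer} we may
then use the same $\xi$ throughout. So $f_\cK$ is locally constant.

(2) If $s\in\cU(\cO_\cK)$, the homomorphism to $\Gamma$ is unramified. Moreover $A_s$ has good
reduction and the residue characteristic is odd, so $\xi$ is unramified as well. The class in
\eqref{mudef} therefore comes from $H^2(\hat\Z,\Z/2)=0$.

(3) If $s\in U(K)$, pull back $c$, $\sigma$ and $\epsilon$ to $\Gal(\bar K/K)$. Then
$$
  \tfrac12\sum_vf_{K_v}(s)=\sum_v\inv_{K_v}\bigl((\sigma-\xi_v)\cup c-\epsilon\bigr).
$$
The right-hand side is the Weil pairing definition of the Cassels--Tate pairing of the image of $c$
with itself \cite[\S12.2]{PS}. So it equals $\iota(A_s/K)/2$.
\end{proof}

We turn to isogenies. For $\phi:A\to B$ over $K$, let $Q(\phi)$ be as in \cite[\S2]{DD}. It is
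multiplicative under composition. Its $p$-part is the order of the cokernel of the map induced by
$\phi$ on the Pontryagin duals, modulo torsion, of the $p^\infty$-Selmer groups. Put
$$
  t_p(A)=\ord_p\bigl(|\Sha_0(A/K)[p^\infty]|\cdot|A(K)_\tors|\cdot|A^t(K)_\tors|\bigr).
$$
The isogeny formula \cite[Thm.~2.2]{DD}, read modulo squares, says that
\begin{equation}\label{isogformula}
  \ord_p\bigl(Q(\phi)Q(\phi^t)\bigr)\equiv t_p(A)+t_p(B)+\ord_pz(\phi)\pmod2 .
\end{equation}
If $A$ is principally polarised, then $t_p(A)$ is even for odd $p$, and
$t_2(A)\equiv\iota(A/K)$.

\begin{theorem}[$=$ Theorem \ref{iisog}]\label{isog}
For every isogeny $\phi:A\to B$ of principally polarised abelian varieties over $K$ and every prime $p$,
$$
  \sum_{\rho\in\cS_\phi}m_\rho\equiv\ord_p\det\bigl(\phi^t\phi\,|\,\X_p(A/K)\bigr)
  \equiv\ord_p\frac{\tilde C(A/K)}{\tilde C(B/K)}\pmod2 .
$$
In any family of such isogenies, this quantity is a local function.
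\end{theorem}

\begin{proof}
The first congruence follows from the definition of $\cS_\phi$. The middle term equals
$\ord_pQ(\phi^t\phi)$. By \eqref{isogformula}, it has the parity of
$$
  \ord_p\bigl(2^{\iota(A/K)+\iota(B/K)}z(\phi)\bigr).
$$
Both claims now follow from Theorem \ref{main} and Lemma \ref{kummer}.
\end{proof}

\begin{corollary}\label{lagrangian}
Let $A\to U$ be a principally polarised abelian scheme. If $A[2]$ has a Lagrangian subgroup scheme,
then $s\mapsto\rk_2(A_s/K)\bmod2$ is local.
\end{corollary}

\begin{proof}
The quotient $B$ by this subgroup has a principal polarisation for which the quotient map $\phi$
satisfies $\phi^t\phi=2$. Apply Theorem \ref{isog} with $p=2$.
\end{proof}

For an arbitrary polarisation $\lambda:A\to A^t$, the analogue of $\iota$ is
$$
  \iota_p(A,\lambda)=t_p(A)+\ord_pQ(\lambda)\bmod2 .
$$

\begin{corollary}\label{nonprincipal}
Let $(A,\lambda)$ and $(A',\lambda')$ be polarised abelian schemes over $U$. Suppose that $\ker\lambda$
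and $\ker\lambda'$ are isomorphic, compatibly with their Weil pairings. Then
$s\mapsto\iota_p(A_s,\lambda_s)+\iota_p(A'_s,\lambda'_s)$ is local for every $p$.
\end{corollary}

\begin{proof}
We use Zarhin's trick. Let $D$ be the common kernel, and $n$ its exponent. The product polarisation
$\lambda''$ of $A''=A\times(A')^7$ has kernel $D^4\times D^4$. An integral quaternion of norm
$-1$ modulo $n$ gives an automorphism of $D^4$ that negates the pairing, and its graph is Lagrangian.
Let $\phi:A''\to B$ be the quotient by this graph. Then $B$ has a principal polarisation for which
$\lambda''=\phi^t\phi$. On each fibre, \eqref{isogformula} gives
$$
  \iota_p(A,\lambda)+7\iota_p(A',\lambda')\equiv\iota_p(A'',\lambda'')
  \equiv t_p(B)+\ord_pz(\phi)\pmod 2.
$$
The right-hand side is local by Theorem \ref{main} and Lemma \ref{kummer}.
\end{proof}

\begin{theorem}[$=$ Theorem \ref{iseln}]\label{seln}
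Suppose that Tate--Shafarevich groups of abelian varieties over number fields are finite. Then
$s\mapsto\rk A_s(K)\bmod2$ is local for every principally polarised abelian scheme $A\to Y$. If $\nu$
denotes its local terms on the framed families, then for all $n\ge1$,
$$
  \frac{|\Sel_n(A/K)|}{|A(K)[n]|}\equiv
  \prod_v n^{\nu(A/K_v)}\gcd(n,2)^{\mu(A/K_v)}\pmod{\Q^{*2}}.
$$
\end{theorem}

\begin{proof}
By hypothesis, $\X_p(A_s/K)$ is dual to $A_s(K)\otimes\Q_p$ for every $p$. So the second claim follows
from the first, together with \eqref{selorder} and Theorem \ref{main}.

For a finite \'etale covering $V\to U$, let $r_V$ be the function $s\mapsto\rk A_s(V_s)\bmod2$ on $U$.
We have to show that $r_U$ is local. Corollary \ref{lagrangian}, followed by a trace, shows that $r_V$
is local in each of the following cases.

(a) The monodromy group of $A[2]$ over $V$ is a $2$-group. It then fixes a Lagrangian subgroup, because
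their number $\prod_{i=1}^g(2^i+1)$ is odd.

(b) The map $V\to U$ factors through a double covering $V\to V'$. The diagonal copy of $A[2]$ is then
Lagrangian in the $2$-torsion of the Weil restriction of $A$ from $V$ to $V'$.

Let $G$ be the monodromy group of $A[2]$ over $U$. By Solomon's induction theorem, an odd multiple of the
trivial character of $G$ is an integral combination of characters $\Ind_H^G\mathbf1$ with $H=Z\rtimes P$,
where $Z$ is cyclic of odd order and $P$ is a $2$-group. So $r_U$ is a sum of functions $r_V$ for the
corresponding coverings $V$. Taking traces, we may assume that $G=Z\rtimes P$.

By (a), $r_V$ is local for the covering $V$ that corresponds to $P$. A composition series of $Z$ breaks
$V\to U$ into steps of odd prime degree. It remains to show that $r_{V_1}-r_{V_0}$ is local for each step
$V_1\to V_0$, and we may assume that $V_0=U$.

Let $q$ be the degree of this step. Its Galois closure $W\to U$ has group $C_q\rtimes\Delta$, where
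$\Delta$ is a cyclic $2$-group acting faithfully on $C_q$. There is a unique irreducible rational
representation $\rho$ of this group on which $C_q$ acts non-trivially, and it has dimension $q-1$. Let
$m_\rho(s)$ be its multiplicity in $A_s(W_s)\otimes\Q$. Then
$$
  r_{V_1}-r_U\equiv m_\rho\cdot\dim\rho^\Delta\pmod2 .
$$
If $\Delta$ is trivial, this is zero. Otherwise we show that $m_\rho\bmod2$ is local.

The group now contains the dihedral group $D_{2q}$, on which $\rho$ stays irreducible. Passing to the covering
$W/D_{2q}$ and taking a trace once more, we may assume that the group is $D_{2q}$. The Brauer relation
$$
  \{1\}-2\,C_2-C_q+2\,D_{2q}
$$
gives an isogeny $\phi$ over $U$ between products of Weil restrictions of $A$, and these are principally
polarised. By the calculation of regulator constants in \cite[Lemma 3.2, Example 3.5]{DD}, which is purely
representation-theoretic, the $q$-adic valuation of the determinant of $\phi_s^t\phi_s$ on rational points has
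the parity of $m_{\mathbf1}+m_{\mathrm{sgn}}+m_\rho$. This sum is therefore local, by Theorem \ref{isog}.
Finally, $m_{\mathbf1}+m_{\mathrm{sgn}}\equiv r_{W/C_q}$ is local by (b).
\end{proof}

We end with three examples. None of them assumes that $\Sha$ is finite.

\begin{example}\label{exbrauer}
Let $\Theta=\sum H_i-\sum H'_j$ be a Brauer relation in $\Gal(F/K)$. It gives an isogeny $\phi$ between the
products of the Weil restrictions of $A$ from the fields $F^{H_i}$ and from the fields $F^{H'_j}$. By
\cite[\S3]{DD}, the middle term in Theorem \ref{isog} is then the left-hand side of \eqref{dd}.

The contributions of $\mu$ cancel in this case. Indeed, restriction to an extension $L/K$ multiplies the
Cassels--Tate pairing by $[L:K]$, so $\iota(A/L)\equiv[L:K]\,\iota(A/K)$ (compare \cite{Ces}). The degrees of the
$F^{H_i}$ and of the $F^{H_j'}$ have the same sum. Hence \eqref{dd} holds as it stands for every principally
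polarised $A$ and every $p$, whether or not the polarisation comes from a rational divisor. This special case does
not need Theorem \ref{main}.
\end{example}

\begin{example}\label{exlagr}
Suppose $A/K$ is principally polarised and $A[2]$ has a Galois stable Lagrangian subgroup, with quotient map
$\phi:A\to B$. Theorem \ref{isog} gives $\rk_2(A/K)\equiv\ord_2z(\phi)+\iota(A/K)+\iota(B/K)$. Combining this with
\eqref{selorder},
$$
  \dim\Sel_2(A/K)-\dim A(K)[2]\equiv
  \sum_v\Bigl(\ord_2\frac{|\coker\phi_v|}{|\ker\phi_v|}+\mu(B/K_v)\Bigr)\pmod2 .
$$
This applies whenever $\Gal(K(A[2])/K)$ is a $2$-group. By Weil restriction, it applies to every principally
polarised abelian variety after any quadratic extension of its ground field. It also applies to $A_1\times A_2$
whenever $A_1[2]$ and $A_2[2]$ are isomorphic as symplectic Galois modules.
\end{example}

\begin{example}
For the Jacobians of a family of smooth curves of genus $g$, the theorem of Poonen and Stoll gives one admissible
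choice of local terms in Theorem \ref{main}: take $f_\cK(s)=1$ exactly when the curve has no $\cK$-rational divisor
of degree $g-1$.

Even these terms can be non-zero where the abelian variety has good reduction. Take a curve of genus $2$ with a
regular model whose special fibre consists of two conjugate curves of genus $1$ meeting transversally in one point.
Its Jacobian has good reduction, but every $\cK$-rational divisor has even degree. This is why
Definition \ref{deflocal} asks for vanishing on the integral points of a model of the base, rather than at all places
of good reduction.
\end{example}

\end{document}
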